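\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sing}{\mathrm{sing}}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
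\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]

\begin{document}
\title[The $p$-rank strata of the hyperelliptic locus]{The $p$-rank strata of the hyperelliptic locus are irreducible}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cH_g^f$ be the moduli space of hyperelliptic curves of genus $g$ and $p$-rank $f$ in odd characteristic $p$. The problem of counting its irreducible components goes back to Achter and Pries. Recent computer experiments suggested that there is one component when $f\geq 1$, and that the number of components grows with $p$ when $f=0$. We prove that $\cH_g^f$ is irreducible for all odd $p$, all $g\geq 3$ and all $0\leq f\leq g$. This confirms the first prediction and refutes the second. The stratum stays irreducible after one numbers the Weierstrass points and adds an odd level structure.
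\end{abstract}

\maketitle

\section{Introduction}
A smooth projective curve $C$ of genus $g$ over an algebraically closed field $k$ of characteristic $p>0$ carries a $p$-linear Frobenius operator $\phi$ on $H^1(C,\cO_C)$. The rank of $\phi^g$ is the \emph{$p$-rank} of $C$, and the dimension of $\ker\phi$ is its \emph{$a$-number}. Thus the curves of $p$-rank $0$ are those on which $\phi$ is nilpotent. Let $\cH_g$ be the moduli stack of smooth hyperelliptic curves of genus $g$ over $k$, and let $\cH_g^f$ be its stratum of $p$-rank $f$. For $p=2$, Pries and Zhu showed that the irreducible components of $\cH_g^f$ correspond to the partitions of $g+1$ into $f+1$ parts \cite{PZ12}. For odd $p$, Glass and Pries proved that $\cH_g^f$ is equidimensional of dimension $g-1+f$ \cite{GP05}. Achter and Pries studied the degenerations and the monodromy of its components \cite{AP11}, but left their number open.

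The answer is classical for $f=g$ and for $g\leq 2$. In these cases the stratum is irreducible, except that the numbers of components of $\cH_1^0$ and $\cH_2^0$ are class numbers which tend to infinity with $p$; see \cite{KO87} and \cite[\S3.2]{AP08}. For $g\geq 3$ and $f<g$, the best evidence comes from the point counts of Bouchet, Davis, Groen, Porat and York \cite{BDGPY}. They conjectured irreducibility in codimensions one and two, and asked whether $\cH_g^f$ is irreducible whenever $f\geq 1$ \cite[Question~5.2]{BDGPY}. For $f=0$ their data pointed the other way. They predicted that the number of components of $\cH_3^0$ tends to infinity with $p$, and asked whether this happens in every genus \cite[\S5.2 and Question~5.4]{BDGPY}.

From now on $p$ is odd. We settle all the remaining cases.

\begin{thm}\label{main}
Let $g\geq 3$ and $0\leq f\leq g$, and let $m$ be an odd positive integer prime to $p$. The moduli space of smooth hyperelliptic curves of genus $g$ and $p$-rank $f$, equipped with a numbering of the Weierstrass points and a symplectic level $m$ structure, is irreducible. In particular, $\cH_g^f$ is irreducible. If $f<g$, then its generic curve has $a$-number $1$.
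\end{thm}

So Question~5.2 of \cite{BDGPY} has a positive answer, the prediction for $\cH_3^0$ is false, and Question~5.4 has a negative answer for every $g\geq 3$. The theorem also says that the monodromy group of $\cH_g^f$ on the Weierstrass points and the $m$-torsion of the Jacobian is $S_{2g+2}\times\Sp_{2g}(\Z/m)$. The symplectic factor was obtained for prime $m$ in \cite{AP11}, under additional hypotheses on $m$ when $f=0$.

Section~2 collects what we need on hyperelliptic curves of compact type and on the variation of $\phi$. Section~3 treats the locus $\cN_g$ of $p$-rank $0$ and deduces the theorem from it. Our starting point is the method by which Chen \cite{C17}, following Premet \cite{P91}, proved the irreducibility of the nilpotent variety of the restricted Lie algebra $W(1;n)_p$. One knows the dimension of every component, describes an irreducible set of regular nilpotent elements, and shows that the other elements form a smaller set by finding a linear subspace which meets that set only at $0$. We replace the $p$-th power map by $\phi$ and apply this method to a weighted tangent cone of $\cN_g$ at a curve with three elliptic tails. It follows that only one component passes through this curve. A degeneration argument in the manner of \cite{FG04,AP08,AP11} then shows that every component passes through it. The induction starts in genus $3$, where $\cN_3$ is a surface and the tangent cones can be reducible. There we use instead a vector bundle over the Fermat curve of degree $p+1$.

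\section{Preliminaries}
\subsection{}\label{2.1}
For a vector or matrix $A$, let $A^{(p)}$ be obtained by raising the entries to the $p$-th power. A $g\times g$ matrix $A$ defines the $p$-linear map $\phi(w)=Aw^{(p)}$, and the matrix of $\phi^g$ is $AA^{(p)}\cdots A^{(p^{g-1})}$. Over a field, $\phi$ is nilpotent if and only if $\phi^g=0$. A vector $e$ is \emph{cyclic} if $e,\phi(e),\dots,\phi^{g-1}(e)$ is a basis. A nilpotent map is \emph{regular} if it has a cyclic vector. Over $k$ this means that its kernel has dimension $1$.

The matrices for which $\phi$ is nilpotent form an irreducible variety of codimension $g$. Indeed, the pairs consisting of a complete flag and a map $\phi$ which lowers it form a vector bundle of total dimension $g^2-g$ over the flag variety. This bundle maps onto the nilpotent matrices, and a regular $\phi$ lowers only one flag.

\subsection{}\label{2.2}
It is enough to prove Theorem~\ref{main} for $m\geq 3$. We fix such an $m$ and a primitive $m$-th root of unity in $k$.

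A stable hyperelliptic curve of compact type is a tree of smooth curves of positive genus. Each of these has an involution with quotient $\PP^1$, and they are glued at fixed points. The remaining $2g+2$ fixed points are the \emph{Weierstrass points}. For $g\geq 1$, let $\cW_g$ be the moduli space of such curves $X$ of genus $g$, with a numbering of the Weierstrass points and a symplectic isomorphism $(\Z/m)^{2g}\cong\Jac(X)[m]$. These objects have no automorphisms, and $\cW_g$ is a smooth scheme of dimension $2g-1$. Taking the quotient by the involution gives a finite map from $\cW_g$ onto the open part of $\overline{M}_{0,2g+2}$ where each node divides the marked points into two sets of odd size.

Let $\cW_g^{\leq f}$ be the closed subset where the $p$-rank is at most $f$, and put $\cN_g=\cW_g^{\leq 0}$. A curve in $\cN_g$ is \emph{regular} if $\phi$ is regular on $H^1(X,\cO_X)$. This is an open condition. A regular curve is smooth, since each irreducible component contributes to $\ker\phi$. We use three known results.
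\begin{enumerate}[\upshape(F1)]
\item $\cW_g^{\leq f}$ is equidimensional of dimension $g-1+f$, and the smooth curves of $p$-rank $f$ are dense in it; see \cite{GP05} and \cite[\S3]{AP11}. Moreover, $\cN_g$ is complete, because a stable curve which is not of compact type has positive $p$-rank.
\item Each irreducible component of $\cW_g^{\leq f}$ contains an irreducible component of $\cN_g$ \cite[Corollary~3.15]{AP11}.
\item The supersingular locus in the moduli space of principally polarized abelian surfaces with a symplectic level structure prime to $p$ is connected \cite[\S7]{O01}. Hence $\cN_2$ is connected.
\end{enumerate}
The first two are stated in the references without level structure, and they pass to the finite \'etale cover $\cW_g$. In (F3) we use the isomorphism $S_6\cong\Sp_4(\F_2)$, by which the Torelli map is a homeomorphism from $\cW_2$ onto the moduli space of level $2m$.

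Let $g\geq 3$. Let $I$ be a set of three indices and $\Lambda\subset(\Z/m)^{2g}$ a hyperbolic plane. The curves with an elliptic tail $E$ which carries the Weierstrass points in $I$ and satisfies $E[m]=\Lambda$ form a divisor $D(I,\Lambda)\cong\cW_1\times\cW_{g-1}$. It meets $\cN_g$ in $\cN_1\times\cN_{g-1}$. This is a finite disjoint union of copies of $\cN_{g-1}$, which we call \emph{slices}. Parts (i) and (ii) of the next lemma follow the arguments of \cite{FG04,AP11}.

\begin{lem}\label{slices}
Let $Z$ be an irreducible component of $\cN_g$.
\begin{enumerate}[\upshape(i)]
\item $Z$ contains a tree of $g$ elliptic curves. If $g\geq 3$, it therefore meets a slice.
\item If $g\geq 3$ and $Z$ meets a slice, then it contains an irreducible component of that slice.
\item If $g\geq 3$, then any two slices are joined by a sequence of slices in which consecutive terms intersect.
\end{enumerate}
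\end{lem}
\begin{proof}
(i) Let $r$ be the largest number of nodes of a curve in $Z$. The curves in $\cW_g$ with exactly $r$ nodes form an affine scheme, since the open strata of $\overline{M}_{0,2g+2}$ are affine. This scheme is locally defined by $r$ equations. Its intersection with $Z$ is closed in $Z$ by the choice of $r$, so it is both complete and affine, hence finite. Thus $r\geq\dim Z=g-1$. A curve with $g-1$ nodes has $g$ components, all of genus $1$.

(ii) Every component of $Z\cap D(I,\Lambda)$ has dimension at least $g-2$, and the slices are equidimensional of dimension $g-2$.

(iii) Suppose that $I\cap I'=\emptyset$ and $\Lambda\perp\Lambda'$. Then every slice in $D(I,\Lambda)$ meets every slice in $D(I',\Lambda')$, as we can attach the two prescribed tails to a curve in $\cN_{g-2}$. So it suffices to show that this relation makes the pairs $(I,\Lambda)$ into a connected graph.

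The triples $I$, joined when disjoint, form a connected graph because $2g+2\geq 7$. Consider next the planes $\Lambda$, joined when orthogonal. Let $x_i,y_i$ be a symplectic basis and $\Lambda_i=\langle x_i,y_i\rangle$. The group $\Sp_{2g}(\Z/m)$ is transitive on the planes, and it is generated by the transvections along the vectors $x_i$, $y_i$ and $x_i-x_{i+1}$. As $g\geq 3$, each of these transvections fixes $\Lambda_1$ or $\Lambda_g$. These two planes are adjacent, so the graph of planes is connected. It also contains a triangle. Finally, the tensor product of two connected graphs with edges is connected when one of them has an odd cycle.
\end{proof}

\subsection{}\label{2.3}
Let $(R,\fm)$ be the completed local ring of $\cW_g$ at a curve $X_0$. It is the universal deformation ring of $X_0$ with its involution. Each node has a smoothing parameter $t$, and these belong to a regular system of parameters. The quotient of $R$ by all of them is the completed tensor product of the deformation rings of the components. Let $X$ be the universal curve over $R$, and put $M=H^1(X,\cO_X)$.

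We recall some standard facts on the de Rham cohomology $\HH$ of the Jacobian of $X$; see \cite{Oda69,Ka72}. It has a perfect alternating pairing and the Gauss--Manin connection $\nabla$. The module $\E$ of regular differentials is Lagrangian, and $\HH/\E=M$. Frobenius induces a $p$-linear map $\Phi:M\to\HH$ which lifts $\phi$. Its values are horizontal, and it takes a basis of $M$ to a basis of a Lagrangian direct summand.

Suppose that $w\in M$ and $\phi(w)\in\fm M$. Then $\Phi(w)$ reduces to a differential $\eta_w$ on $X_0$, which is nonzero if $w\notin\fm M$. For $\omega\in\E$ we have $d\langle\omega,\phi(w)\rangle=\langle\nabla\omega,\Phi(w)\rangle$. If $X_0$ is smooth, then $\fm/\fm^2$ is the space of quadratic differentials fixed by the involution, and the Kodaira--Spencer map is multiplication of differentials \cite{OS80}. In that case, up to a sign which we ignore,
\begin{equation}\label{KS}
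\langle\omega,\phi(w)\rangle\equiv\omega\,\eta_w\pmod{\fm^2}.
\end{equation}
Computations of this kind go back to Koblitz \cite{Ko75}. The coordinates in the following lemma are modelled on those of Oort \cite{O00}.

\begin{lem}\label{regular}
Let $X_0\in\cN_g$ be regular, let $e\in M$ lift a cyclic vector, and write $\phi^g(e)=\sum_{i=1}^g a_i\phi^{i-1}(e)$. Then $a_1,\dots,a_g$ belong to a regular system of parameters of $R$. Every $\cW_g^{\leq f}$, with its reduced structure, is smooth at $X_0$.
\end{lem}
\begin{proof}
Let $\omega_1,\dots,\omega_g$ be dual to the basis $e_i=\phi^{i-1}(e)$. By \eqref{KS} we have $a_i\equiv\omega_i\eta_{e_g}$, and these quadratic differentials are linearly independent. Consider a geometric point of $\Spec R$, and let $i$ be the least index with $a_i\neq 0$ there. Then $\phi$ is bijective on the span of $e_i,\dots,e_g$ and nilpotent on the quotient. Hence $\cW_g^{\leq f}$ is given by $a_1=\dots=a_{g-f}=0$.
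\end{proof}

Let $P$ be a smooth point of a curve as in \S\ref{2.2}, with local coordinate $y$. We write $\ev_P\in H^1(\cO)$ for the class of the principal part $1/y$. Under Serre duality it is the functional $\omega\mapsto(\omega/dy)(P)$, so it is nonzero. The next lemma is a version for $\phi$ of the classical formula for the periods of a degenerating curve \cite[Ch.~III]{F73}.

\begin{lem}\label{node}
Let $B$ be a complete local Noetherian $k$-algebra with residue field $k$. Glue two curves $X'$ and $X''$ of compact type over $B$ along sections $P'$ and $P''$ of their smooth loci, with coordinates $x$ and $y$. Let $X_\epsilon$ be the deformation over $B[\epsilon]/(\epsilon^2)$ which is given by $xy=\epsilon$ at the new node and is constant elsewhere.

Let $w\in H^1(X',\cO)$ satisfy $\phi(w)=0$. Represent $w$ by principal parts away from $P'$ and the nodes, and let $\psi$ be a function on $X'$ whose principal parts are their $p$-th powers. Then every lift $\tilde w\in H^1(X_\epsilon,\cO)$ of $w$ satisfies
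\[
\phi(\tilde w)=\epsilon\,\frac{d\psi}{dx}(P')\,\ev_{P''}.
\]
\end{lem}
\begin{proof}
Since $\epsilon^p=0$, the class $\phi(\tilde w)$ does not depend on the lift. It is represented by the principal parts of $\psi$. We may assume that $\psi=cx+O(x^2)$ at $P'$. Choose a function $r$ on $X''$ with $r=1/y+O(y)$ at $P''$, whose other poles lie in the smooth locus.

The element $\psi(x)+\epsilon c(r(y)-1/y)$ is regular at the node of $X_\epsilon$. It equals $\psi$ on the branch of $X'$. It equals $\epsilon cr$ on the branch of $X''$, where $x=\epsilon/y$. So $\psi$ and $\epsilon cr$ glue to a function on $X_\epsilon$, and the sum of its principal parts is $0$ in cohomology. The principal parts of $r$ away from $P''$ represent $-\ev_{P''}$, and the formula follows.
\end{proof}

Suppose that $B=k$ and that $w\neq 0$ is supported on one component $C$. Then we can take $\psi$ constant on the other components, and $d\psi$ is a nonzero regular differential on $C$. It is exact, so it is killed by the Cartier operator and annihilates the image of $\phi$.

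We apply the lemma with coordinates $x,y$ which are negated by the involution. Then $X_\epsilon$ is hyperelliptic. Under the classifying map from $R$, the parameter of the chosen node goes to a unit times $\epsilon$, and those of the other nodes go to $0$.

The last lemma of this subsection is a form of the Norman--Oort coordinates \cite{NO80}.

\begin{lem}\label{symm}
Suppose that $\phi=0$ on $H^1(X_0,\cO)$. Then $M$ has a basis in which the matrix $T$ of $\phi$ is symmetric, and whose reduction is adapted to the components of $X_0$. Given a node with parameter $t$, we may also assume that the basis is adapted modulo $t$ to the two sides of that node. If $g\leq 2$, then the entries $T_{ij}$ with $i\leq j$ form a regular system of parameters of $R$.
\end{lem}
\begin{proof}
Choose a Lagrangian complement to $\E$ in $\HH$ which respects the decomposition of the Jacobian modulo $t$, and identify it with $M$. Write $\Phi=\vartheta+\phi$, where $\vartheta$ takes values in $\E$. The image of $\Phi$ is isotropic, so
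\[
\langle\vartheta(w),\phi(w')\rangle=\langle\vartheta(w'),\phi(w)\rangle .
\]
The form $\langle\vartheta(w),w'\rangle$ is $p$-linear in $w$ and linear in $w'$. It is nondegenerate because $\vartheta\equiv\Phi$ modulo $\fm$. By Lang's theorem it has an orthonormal basis over $k$ on each component. If $G$ is its Gram matrix, then the equation ${}^{\mathrm t}U^{(p)}GU=1$ is \'etale in $U$. Hence this basis lifts uniquely to an orthonormal basis $(e_i)$ of $M$. By uniqueness the lift respects the decomposition modulo $t$. Now $T_{ij}=\langle\vartheta(e_i),\phi(e_j)\rangle$ is symmetric.

If $X_0$ is smooth of genus at most $2$, then $T_{ij}\equiv\omega_i\omega_j$ by \eqref{KS}, where $(\omega_i)$ is the dual basis. These products form a basis of $\fm/\fm^2$. If $X_0$ is a union of two elliptic curves, then $T_{11}$ and $T_{22}$ are parameters of $R/(t)$, and $T_{12}$ is a unit times $t$ by Lemma~\ref{node}.
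\end{proof}

\subsection{}\label{2.4}
Give the variables of $R=k[[x_1,\dots,x_r]]$ positive integer weights. The \emph{initial form} of a nonzero series is its homogeneous part of lowest weight. For an ideal $J$, let $\init(J)\subset k[x_1,\dots,x_r]$ be the ideal spanned by the initial forms of its elements. Passing to the associated graded module preserves the dimension of a finitely generated $R$-module. We need the following standard consequence.

\begin{lem}\label{initial}
Let $J\subset R$ be a proper ideal such that every irreducible component of $\Spec R/J$ has dimension at least $s$. Suppose that $\init(J)$ contains an ideal $J_0$ which defines an irreducible and generically reduced scheme of dimension $s$. Then $\Spec R/J$ is irreducible. Moreover, a series whose initial form is not in $\sqrt{J_0}$ is not in $\sqrt J$.
\end{lem}
\begin{proof}
Put $\fp=\sqrt{J_0}$ and $I=\sqrt J$, and let $\fq$ be a minimal prime over $J$. The zero set of $\init(\fq)$ has dimension at least $s$ and lies in that of $J_0$. Hence
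\[
J_0\subset\init(I)\subset\init(\fq)\subset\fp ,
\]
which gives the last assertion. These four ideals agree after localization at $\fp$. So $\init(\fq)/\init(I)$, and therefore $\fq/I$, has dimension less than $s$. A second minimal prime would lie in the support of $\fq/I$, which is impossible.
\end{proof}

\section{The variety \texorpdfstring{$\cN_g$}{Ng}}
\subsection{}\label{3.1}
We begin with a family of matrices which will turn out to describe a weighted tangent cone of $\cN_g$. Let $h\geq 1$ and $g=h+3$, and fix $\kappa_1,\kappa_2,\kappa_3\in k^*$. For a point
\[
(a_1,\dots,a_h,b_1,b_2,b_3,d_1,d_2,d_3)\in\A^{g+3},
\]
define a $p$-linear map $\phi_0$ on the space with basis $e_1,\dots,e_h,v_1,v_2,v_3$ by
\begin{equation}\label{model}
\begin{aligned}
\phi_0(e_i)&=e_{i+1}\qquad(i<h),\\
\phi_0(e_h)&=\sum_{i=1}^h a_ie_i+\sum_{j=1}^3b_jv_j,\\
\phi_0(v_j)&=\kappa_jb_je_1+d_jv_j .
\end{aligned}
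\end{equation}
Let $\cN\subset\A^{g+3}$ be the closed subscheme defined by the entries of the matrix of $\phi_0^g$. By \S\ref{2.1} and the dimension theorem \cite[Ch.~I, Proposition~7.1]{H77}, all its components have dimension at least $3$.

Give the basis vectors the weights $|e_i|=(p+1)p^{i-1}$ and $|v_j|=p^h+1$. Give the coordinates the positive weights
\begin{equation}\label{weights}
|a_i|=(p+1)(p^h-p^{i-1}),\qquad |b_j|=p^{h+1}-1,\qquad |d_j|=(p-1)(p^h+1).
\end{equation}
For basis vectors $v$ and $v'$, the coefficient of $v'$ in $\phi_0^r(v)$ is then homogeneous of weight $p^r|v|-|v'|$. In particular, $\cN$ is a cone for these weights.

Put $q_j=\kappa_jb_j^{p+1}$ and $\delta_j=b_j^{p-1}d_j$. Let $\cN_\sing$ be the closed subset of $\cN$ where $\sum_{j\in J}q_j=0$ for some nonempty $J\subset\{1,2,3\}$, and let $\cN_\reg$ be its complement. We read the index $j$ modulo $3$ and write
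\[
[r]=1+p+\dots+p^{r-1},\qquad
\Delta=\sum_{j=1}^3\delta_j^{p+1}(\delta_{j+1}-\delta_{j+2}).
\]

\begin{lem}\label{reglocus}
At every point of $\cN_\reg$ the vector $e_1$ is cyclic, the $\delta_j$ and $\Delta$ are nonzero, and
\begin{equation}\label{kummer}
\big(\kappa_jb_j^{p+1}\big)^{p^{g-1}}=F_j:=-\,\frac{\delta_j^{[g]}(\delta_{j+1}-\delta_{j+2})}{\Delta}\qquad(j=1,2,3).
\end{equation}
The point is determined by the $b_j$ and $\delta_j$, and $\cN$ is smooth of dimension $3$ there.
\end{lem}
\begin{proof}
The vectors $w_j=b_jv_j$ are nonzero and satisfy
\begin{equation}\label{rel}
\phi_0^h(e_1)=\sum_{i=1}^ha_i\phi_0^{i-1}(e_1)+w_1+w_2+w_3,\qquad
\phi_0(w_j)=q_je_1+\delta_jw_j .
\end{equation}
If $\delta_j\neq 0$, we can solve the second equation by iteration, since $\phi_0$ is nilpotent. This gives
\begin{equation}\label{series}
w_j=-\sum_{r\geq 0}\frac{q_j^{p^r}}{\delta_j^{[r+1]}}\,\phi_0^r(e_1).
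\end{equation}
Suppose that $J=\{j\mid\delta_j=0\}$ is nonempty, and put $w=\sum_{j\in J}w_j\neq 0$. Then $\phi_0(w)$ is a nonzero multiple of $e_1$. By \eqref{rel} and \eqref{series}, $w$ lies in the span of the $\phi_0^r(w)$ with $r\geq 1$. This contradicts nilpotency. So all $\delta_j$ are nonzero, and \eqref{series} shows that $e_1$ is cyclic.

Now substitute \eqref{series} in the first equation of \eqref{rel}. The coefficients of $\phi_0^r(e_1)$ with $r<h$ express the $a_i$ in terms of the $q_j$ and $\delta_j$. As $d_j=\delta_jb_j^{1-p}$, the point is determined by the $b_j$ and $\delta_j$. Raise the equations for $r=h,\,h+1,\,h+2$ to the powers $p^2,\,p,\,1$. In terms of $\zeta_j=q_j^{p^{g-1}}/\delta_j^{[g]}$ they become
\[
\sum_j\delta_j^{p+1}\zeta_j=-1,\qquad\sum_j\delta_j\zeta_j=0,\qquad\sum_j\zeta_j=0 .
\]
The first and third show that the $\delta_j$ are not all equal. The last two then give $\zeta_j=\lambda(\delta_{j+1}-\delta_{j+2})$ for some $\lambda$, and the first gives $\lambda\Delta=-1$. This proves \eqref{kummer}.

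It remains to bound the tangent space. The vector $z=\phi_0^{g-1}(e_1)$ spans $\ker\phi_0$. Let $z_0,z_1,z_2,z_3$ be its coefficients at $e_h,v_1,v_2,v_3$. From $\phi_0(z)=0$ we get $z_0^pb_j+z_j^pd_j=0$, so these four coefficients are all zero or all nonzero. They are nonzero, because $\phi_0$ is injective on the span of $e_1,\dots,e_{h-1}$. Since $p$-th powers have zero derivative, the partial derivatives of $\phi_0^g(e_1)$ with respect to $a_i$ and $d_j$ are $z_0^pe_i$ and $z_j^pv_j$. These $g$ vectors are independent. Hence the tangent space of $\cN$ has dimension at most $3$.
\end{proof}

\begin{lem}\label{kummerirr}
Regard the $\delta_j$ as independent variables, and let $U\subset\A^3$ be the open set where $\Delta$ and the $F_j$ are nonzero. The subvariety $K\subset U\times\A^3$ defined by \eqref{kummer} is irreducible of dimension $3$.
\end{lem}
\begin{proof}
As a polynomial in $\delta_3$, $\Delta$ has degree $p+1$ and satisfies
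\[
\Delta-\delta_3\frac{\partial\Delta}{\partial\delta_3}=\delta_1\delta_2(\delta_1-\delta_2)^p .
\]
So it is separable and has nonzero constant term. By symmetry, each $\delta_i-\delta_j$ is a simple factor of $\Delta$. Since $p+1>2$, there is a further simple irreducible factor which involves $\delta_3$, and it is not $\delta_3$ itself. The orders of $(F_1,F_2,F_3)$ along these four factors are
\[
(0,-1,-1),\quad(-1,0,-1),\quad(-1,-1,0),\quad(-1,-1,-1).
\]
These vectors generate $\Z^3$. By Kummer theory, adjoining $(p+1)$-th roots of the $F_j$ to $k(\delta_1,\delta_2,\delta_3)$ gives a field of degree $(p+1)^3$. Thus the resulting finite \'etale cover of $U$ is irreducible. The variety $K$ is homeomorphic to this cover.
\end{proof}

We now bound the rest of $\cN$ by a linear subspace, as in \cite{P91,C17}.

\begin{lem}\label{singlocus}
We have $\dim\cN_\sing\leq 2$.
\end{lem}
\begin{proof}
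Choose $b^0\in k^3$ such that $\sum_{j\in J}\kappa_j(b_j^0)^{p+1}\neq 0$ for all nonempty $J$. Let $V\subset\A^{g+3}$ be the $(g+1)$-dimensional subspace where $(b_1,b_2,b_3)\in kb^0$. At a point of $V\cap\cN_\sing$ all $b_j$ vanish. Then $\phi_0$ is the direct sum of a companion matrix and three maps of size $1$, and nilpotency forces all $a_i$ and $d_j$ to vanish. So $V\cap\cN_\sing=\{0\}$. Every component of the cone $\cN_\sing$ contains $0$, and $V$ has codimension $2$. The dimension theorem gives the result.
\end{proof}

\begin{pro}\label{cone}
The scheme $\cN$ is irreducible of dimension $3$ and generically reduced. At its generic point $e_1$ is cyclic.
\end{pro}
\begin{proof}
All components of $\cN$ have dimension at least $3$, so $\cN_\reg$ is dense by Lemma~\ref{singlocus}. By Lemma~\ref{reglocus}, it is smooth of dimension $3$ and maps injectively to $K$. By Lemma~\ref{kummerirr}, the image of each of its components contains a dense open subset of $K$. Hence it has only one component.
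\end{proof}

\begin{rmk}
With one vector $v_1$ in place of three, the same computation gives $q_1^{p^{g-1}}=-\delta_1^{[g]}$. For even $g$ the exponent $[g]$ is divisible by $p+1$, and this equation has $p+1$ components. This is why we do not work with a single elliptic tail.
\end{rmk}

\subsection{}\label{3.2}
Let $g\geq 4$ and $h=g-3$, and suppose that $C\in\cN_h$ is regular. Up to a scalar there is one nonzero differential $\omega$ on $C$ which annihilates the image of $\phi$. It has $2h-2$ zeros, so we can choose three Weierstrass points $P_1,P_2,P_3$ where it does not vanish. Attach a supersingular elliptic curve $E_j$ at each $P_j$. With any numbering and level structure, the resulting curve $X_0$ is a point of $\cN_g$.

\begin{pro}\label{tails}
Exactly one irreducible component of $\cN_g$ passes through $X_0$, and it contains regular curves.
\end{pro}
\begin{proof}
We use the notation of \S\ref{2.3}. Let $t_j$ be the parameter of the node $P_j$, and put $\ft=(t_1,t_2,t_3)$. The module $M/\ft M$ is a direct sum of four $\phi$-stable parts, one for each component. Choose $e_1\in M$ which lifts a cyclic vector of the part belonging to $C$, and $v_j\in M$ which lifts a generator of the part belonging to $E_j$. Put $e_i=\phi^{i-1}(e_1)$ for $i\leq h$. These vectors form a basis of $M$, and we write
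\[
\phi(e_h)=\sum_ia_ie_i+\sum_jb_jv_j,\qquad
\phi(v_j)=\sum_ic_{ji}e_i+d_jv_j+\sum_{l\neq j}d_{jl}v_l .
\]
Here $b_j$, $c_{ji}$ and $d_{jl}$ lie in $\ft$. By Lemma~\ref{regular}, applied to $C$ and the $E_j$, the $a_i$ and $d_j$ belong to a regular system of parameters of $R/\ft$.

Apply Lemma~\ref{node} with $B=k$ to each node. For $w=e_h$, the differential $d\psi$ is a nonzero multiple of $\omega$. For $w=v_j$, it is a nowhere vanishing differential on $E_j$ and is zero on the other components. The coefficient of $e_1$ in $\ev_{P_j}$ is a nonzero multiple of $\omega(P_j)$. We conclude that
\[
b_j\equiv\beta_jt_j,\qquad c_{j1}\equiv\kappa_jb_j,\qquad d_{jl}\equiv 0\pmod{\fm\ft}
\]
for some $\beta_j,\kappa_j\in k^*$. In particular, $\ft=(b_1,b_2,b_3)$. The $a_i,b_j,d_j$ extend to a regular system of parameters of $R$ by $h-1$ further elements. Give these further elements weight $1$, and use \eqref{weights} for the others.

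We claim that, for basis vectors $v$ and $v'$, the coefficient of $v'$ in $\phi(v)$ has no terms of weight less than $p|v|-|v'|$, and that its part of that weight is the corresponding entry of \eqref{model}. This is clear for $\phi(e_i)$ and for $d_j$. Elements of $\ft$ have only terms of weight at least $|b_j|$, and elements of $\fm\ft$ have only terms of greater weight. The claim for $c_{ji}$ and $d_{jl}$ therefore follows from
\[
p|v_j|-|e_1|=|b_j|,\qquad p|v_j|-|e_i|<|b_j|\ \ (i\geq 2),\qquad p|v_j|-|v_l|\leq|b_j| .
\]

Let $J\subset R$ be generated by the entries of the matrix of $\phi^g$. It defines the germ of $\cN_g$ at $X_0$, whose components have dimension $g-1$ by (F1). By the claim, every nonzero entry of $\phi_0^g$ is the initial form of the corresponding entry of $\phi^g$. So $\init(J)$ contains the ideal of $\cN\times\A^{h-1}$. This scheme is irreducible and generically reduced of dimension $h+2=g-1$, by Proposition~\ref{cone}. Lemma~\ref{initial} shows that $\Spec R/J$ is irreducible.

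In the same way, the determinant of $e_1,\phi(e_1),\dots,\phi^{g-1}(e_1)$ has as its initial form the corresponding determinant for $\phi_0$. That form does not vanish on $\cN$. By Lemma~\ref{initial}, the generic point of $\Spec R/J$ is regular.
\end{proof}

\subsection{}\label{3.3}
We turn to genus $3$. The slices are now copies of $\cN_2$, which need not be irreducible, so we must study $\cN_3$ at the points where their components cross. We start with two preparatory lemmas.

\begin{lem}\label{genus2}
Let $\Gamma$ be an irreducible component of $\cN_2$, and let $P$ be one of the six numbered Weierstrass points. The generic curve of $\Gamma$ is regular, and on this curve $\ev_P$ does not lie in the image of $\phi$.
\end{lem}
\begin{proof}
By Lemma~\ref{slices}(i), $\Gamma$ contains a union of two elliptic curves. In the coordinates of Lemma~\ref{symm} at this point, $\cN_2$ is the union of the lines $T=\sigma\,n\,{}^{\mathrm t}n$, where $\sigma$ is a parameter and $n=(n_1,n_2)\neq 0$ satisfies $n_1^{p+1}+n_2^{p+1}=0$. At the generic point of such a line, the image of $\phi$ is spanned by $n$, and both coordinates of $n$ are nonzero. But $\ev_P$ specializes to a nonzero multiple of a basis vector.
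\end{proof}

Identify symmetric $3\times 3$ matrices with $S^2k^3$, so that the product $ny$ of two vectors is the matrix $(n\,{}^{\mathrm t}y+y\,{}^{\mathrm t}n)/2$. Write $n\cdot y$ for the standard scalar product. Let $\cY$ be the set of symmetric $T$ for which $\phi(w)=Tw^{(p)}$ is nilpotent. Let $\cF\subset\PP^2$ be the Fermat curve $n\cdot n^{(p)}=0$. We use the same letter for a point of $\cF$ and a vector representing it.

For $n\in\cF$, put $n''=n^{(p^2)}$ and $L_n=\{w\mid w\cdot n^{(p)}=0\}$. Then $L_n$ is the tangent line of $\cF$ at $n$, and it contains $n$ and $n''$. Call $n$ \emph{rational} if $kn''=kn$, and define a plane in $S^2k^3$ by
\[
\Pi_n=\begin{cases}kn^2+k(n'')^2&\text{if $n$ is not rational,}\\ nL_n&\text{if $n$ is rational.}\end{cases}
\]

\begin{lem}\label{bundle}
The planes $\Pi_n$ form a vector bundle $\Pi$ over $\cF$, and their union is $\cY$.
\end{lem}
\begin{proof}
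Near a rational point, parametrize $\cF$ by a coordinate $u$ defined over $\F_{p^2}$. Then $n''$ is constant to first order in $u$. So the limit of $kn^2+k(n'')^2$ is spanned by $n^2$ and $n\,dn/du$, and it equals $nL_n$. This proves the first assertion.

If $T=\alpha n^2+\gamma(n'')^2$, then $\phi$ has image in $kn+kn''$, maps $n''$ into $kn$, and kills $n$. Hence $\Pi_n\subset\cY$ for nonrational $n$, and by continuity for all $n$.

Conversely, let $T\in\cY$ be nonzero. If $T$ has rank $1$, then $T=n^2$ with $n\in\cF$. If $T$ has rank $2$, then $\phi$ is regular. Let $n$ span its kernel, so that $Tn^{(p)}=0$. By symmetry the image of $\phi$ is $L_n$, and $T\in S^2L_n$. This image contains $n$, so $n\in\cF$. The equality $\phi(L_n)=kn$ says that $Ty\in kn$ whenever $y\cdot n''=0$. For nonrational $n$, this forces the coefficient of $nn''$ in $T$ to vanish. For rational $n$, it forces $T\in nL_n$.
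\end{proof}

\begin{pro}\label{genus3}
Let $X_0\in\cN_3$ be a reducible curve with $\phi=0$ on $H^1(X_0,\cO)$. Exactly one irreducible component of $\cN_3$ passes through $X_0$, and it contains regular curves.
\end{pro}
\begin{proof}
Write $X_0=C\cup E$, where $C$ has genus $2$ and the elliptic tail $E$ is attached at $P\in C$. Let $t$ be the parameter of this node. Lemma~\ref{symm} gives a basis of $M$, with last vector $e$ belonging to $E$, in which
\[
T=\begin{pmatrix}T_C&\tau\\{}^{\mathrm t}\tau&d\end{pmatrix},\qquad\tau=t\xi,\quad\xi\in R^2 .
\]
The three entries of $T_C$, together with $d$, form a regular system of parameters of $R/(t)$. By Lemma~\ref{node}, the reduction $n_0\in k^2$ of $\xi$ is a nonzero multiple of $\ev_P$.

Complete $n_0$ to a basis $n_0,n_1$ of $k^2$, and write $\tau=\tau_0n_0+\tau_1n_1$. Then $\tau_0$ is a unit times $t$, and $\tau_1=\mu\tau_0$ with $\mu\in\fm$. Let $R'$ be the power series ring in the six entries of a symmetric matrix. We have shown that
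\[
R=R'/(\theta),\qquad\theta=\tau_1-\mu\tau_0,
\]
where $\mu$ is now a power series without constant term. The germ of $\cN_3$ is the intersection of $\cY$ with $\theta=0$.

Let $S$ be the hypersurface $\theta=0$ in the base change of $\Pi\to S^2k^3$ to $\Spec R'$. It is proper over $\Spec R'$, and by Lemma~\ref{bundle} its image is the germ of $\cN_3$. Its closed fibre is the zero section $\cF$, which is connected. We shall prove that the completed local ring of $S$ at each closed point of $\cF$ is a domain. Every irreducible component of $S$, and every nonempty intersection of two components, meets the closed fibre. It will follow that $S$ is irreducible, and hence that the germ of $\cN_3$ is irreducible.

\emph{The smooth points.} The linear part of $\theta$ is $\tau_1$. So $S$ is smooth at $n\in\cF$ unless $\tau(\Pi_n)\subset kn_0$. Suppose that this inclusion holds. Write $n=n_C+ue$ with $n_C\in k^2$, and similarly $y=y_C+y_Ee$ for any vector $y$. Then
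\[
\tau(ny)=(uy_C+y_En_C)/2 .
\]
Assume first that $u\neq 0$. From $\tau(n^2)=un_C$ we get $n_C\in kn_0$. If $n$ is not rational, then $n''_C\in kn_0$ for the same reason. If $n$ is rational, then $y_C\in kn_0$ for all $y\in L_n$. In both cases $L_n=kn_0+ke$. But $e\in L_n$ means that $u=0$, a contradiction. So $u=0$. Then $n$ is rational and $e\in L_n$, and $\tau(ne)=n/2$ shows that $n=n_0$ in $\PP^2$.

Thus the only point left to consider is $n_0$, and only if $n_0\in\cF$. This cannot happen when $C$ is reducible, because $n_0$ is then a multiple of a basis vector. So we may assume that $C$ is smooth.

\emph{The remaining point.} Rescale $n_0$ and choose $n_1$ so that both are defined over $\F_{p^2}$, with $n_1\cdot n_1^{(p)}=0$ and $n_0\cdot n_1^{(p)}=1$. Near $n_0$, the curve $\cF$ is parametrized by
\[
n=n_0+ue+\nu n_1,\qquad\nu^p+\nu+u^{p+1}=0 .
\]
Here $\nu$ is a power series in $u$ of order $p+1$. Put $u''=u^{p^2}$ and $\nu''=\nu^{p^2}$. Near $u=0$ the points of $\Pi$ are
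\[
T=\alpha\,\frac{n^2-(n'')^2}{u-u''}+\sigma\,(n'')^2 .
\]
Taking the component $\tau$, we find
\[
\tau_0=\alpha+\sigma u'',\qquad\tau_1=\alpha\rho+\sigma u''\nu'',\qquad\text{where }\rho=\frac{u\nu-u''\nu''}{u-u''} .
\]
The series $\rho$ has order $p+1$. We take $u,\tau_0,\sigma$ as formal coordinates on $\Pi$. Then $\mu\in(\tau_0,\sigma)$ and
\begin{equation}\label{theta}
\theta=\tau_0(\rho-\mu)+\sigma u''(\nu''-\rho).
\end{equation}

The line $u=\tau_0=0$ is the family $T=\sigma n_0^2$. Along it $t=0$, the tail $E$ is constant, and $C$ moves along a branch of $\cN_2$ on which the image of $\phi$ is generically spanned by $n_0$. By Lemma~\ref{node} with $B=k[[\sigma]]$, the class $\ev_P$ along this branch is proportional to $\xi$, hence to $n_0+\mu n_1$. So Lemma~\ref{genus2} shows that
\begin{equation}\label{mu}
\mu\notin(u,\tau_0).
\end{equation}

Suppose that $\theta=\theta_1\theta_2$ for nonunits $\theta_1,\theta_2\in k[[u,\tau_0,\sigma]]$. By \eqref{theta}, $\theta$ is a unit times $u^{p^2+p+1}\sigma$ modulo $\tau_0$. Hence, up to units and order,
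\[
\theta_1\equiv u^i\sigma,\quad\theta_2\equiv u^j\pmod{\tau_0},\qquad j\geq 1,\quad i+j=p^2+p+1 .
\]
Comparing the coefficients of $\tau_0$ gives $\rho-\mu\in(\tau_0,u^j,u^i\sigma)$. If $i>0$, this contradicts \eqref{mu}. If $i=0$, then setting $\tau_0=\sigma=0$ shows that $\rho$ has order at least $p^2+p+1$, which is also false. So $\theta$ is irreducible, and the completed local ring of $S$ is a domain.

\emph{Regular curves.} The matrices of rank at most $1$ in $\cY$ form the irreducible two-dimensional cone $\{n^2\mid n\cdot n^{(p)}=0\}$. The linear part of $\theta$ does not vanish on this cone, since $\cF$ is not contained in the union of the lines $u=0$ and $n_C\in kn_0$. Therefore the nonregular curves have dimension at most $1$ in the germ of $\cN_3$, which has dimension $2$.
\end{proof}

\subsection{}\label{3.4}
We can now pass from these local statements to the whole of $\cN_g$.

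\begin{thm}\label{zero}
For every $g\geq 3$, the variety $\cN_g$ is irreducible and contains regular curves.
\end{thm}
\begin{proof}
First let $g=3$, and let $\Sigma$ be the union of all slices. It is a connected curve, by (F3) and Lemma~\ref{slices}(iii). Suppose that two distinct irreducible components of $\Sigma$ meet at $X_0$. If they lie in different slices, then $X_0$ has two elliptic tails, so it is a chain of three supersingular elliptic curves. If they lie in the same slice, then $\cN_2$ is singular at the genus $2$ part of $X_0$, and this part is not regular by Lemma~\ref{regular}. In both cases $\phi=0$ on $H^1(X_0,\cO)$. By Proposition~\ref{genus3}, a component of $\cN_3$ which contains one of the two curves contains the other.

Every component of $\cN_3$ contains a component of $\Sigma$, by Lemma~\ref{slices}(i) and (ii). It therefore contains all of $\Sigma$. Applying Proposition~\ref{genus3} at any chain of three elliptic curves proves the theorem for $g=3$.

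Now let $g\geq 4$, and assume the theorem in genera $3,\dots,g-1$. Then the slices are irreducible. By Lemma~\ref{slices}(ii), a component of $\cN_g$ contains every slice that it meets. By parts (i) and (iii) of that lemma, it contains all slices. There is a regular curve in $\cN_{g-3}$: this is clear for $g=4$, follows from Lemma~\ref{genus2} for $g=5$, and holds by induction for $g\geq 6$. So the curve $X_0$ of \S\ref{3.2} exists. It lies on a slice, hence on every component of $\cN_g$. Proposition~\ref{tails} finishes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By (F2) and Theorem~\ref{zero}, every irreducible component of $\cW_g^{\leq f}$ contains $\cN_g$. In particular, all components pass through the same regular curve. By Lemma~\ref{regular}, $\cW_g^{\leq f}$ is smooth at that curve, so it has only one component. The moduli space in the theorem is a dense open subset of $\cW_g^{\leq f}$ by (F1), and it maps onto $\cH_g^f$. Hence both are irreducible.

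A regular curve has $a$-number $1$. By semicontinuity, the generic curve of $\cW_g^{\leq f}$ has $a$-number at most $1$. For $f<g$ the map $\phi$ is not bijective, so the $a$-number is exactly $1$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AP08}
J.~Achter and R.~Pries, \emph{Monodromy of the $p$-rank strata of the moduli space of curves}, Int. Math. Res. Not. (2008), no.~15, Art. ID rnn053.

\bibitem{AP11}
J.~Achter and R.~Pries, \emph{The $p$-rank strata of the moduli space of hyperelliptic curves}, Adv. Math. 227 (2011), 1846--1872.

\bibitem{BDGPY}
T.~Bouchet, E.~Davis, S.~R.~Groen, Z.~Porat and B.~York, \emph{Heuristics for (ir)reducibility of $p$-rank strata of the moduli space of hyperelliptic curves}, arXiv:2506.06457, 2025.

\bibitem{C17}
C.~Chen, \emph{The nilpotent variety of $W(1;n)_p$ is irreducible}, arXiv:1707.02881, 2017.

\bibitem{FG04}
C.~Faber and G.~van der Geer, \emph{Complete subvarieties of moduli spaces and the Prym map}, J. Reine Angew. Math. 573 (2004), 117--137.

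\bibitem{F73}
J.~Fay, \emph{Theta Functions on Riemann Surfaces}, Lecture Notes in Mathematics, 352, Springer, 1973.

\bibitem{GP05}
D.~Glass and R.~Pries, \emph{Hyperelliptic curves with prescribed $p$-torsion}, Manuscripta Math. 117 (2005), 299--317.

\bibitem{H77}
R.~Hartshorne, \emph{Algebraic Geometry}, Graduate Texts in Mathematics, 52, Springer, 1977.

\bibitem{KO87}
T.~Katsura and F.~Oort, \emph{Families of supersingular abelian surfaces}, Compositio Math. 62 (1987), 107--167.

\bibitem{Ka72}
N.~Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972), 1--118.

\bibitem{Ko75}
N.~Koblitz, \emph{$p$-adic variation of the zeta-function over families of varieties defined over finite fields}, Compositio Math. 31 (1975), 119--218.

\bibitem{NO80}
P.~Norman and F.~Oort, \emph{Moduli of abelian varieties}, Ann. of Math. 112 (1980), 413--439.

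\bibitem{Oda69}
T.~Oda, \emph{The first de Rham cohomology group and Dieudonn\'e modules}, Ann. Sci. \'Ecole Norm. Sup. (4) 2 (1969), 63--135.

\bibitem{O00}
F.~Oort, \emph{Newton polygons and formal groups: conjectures by Manin and Grothendieck}, Ann. of Math. 152 (2000), 183--206.

\bibitem{O01}
F.~Oort, \emph{A stratification of a moduli space of abelian varieties}, in: Moduli of Abelian Varieties (Texel Island, 1999), Progress in Mathematics, 195, Birkh\"auser, 2001, 345--416.

\bibitem{OS80}
F.~Oort and J.~Steenbrink, \emph{The local Torelli problem for algebraic curves}, in: Journ\'ees de G\'eom\'etrie Alg\'ebrique d'Angers 1979, Sijthoff \& Noordhoff, 1980, 157--204.

\bibitem{P91}
A.~Premet, \emph{The theorem on restriction of invariants, and nilpotent elements in $W_n$}, Math. USSR Sbornik 73 (1992), 135--159.

\bibitem{PZ12}
R.~Pries and H.~J.~Zhu, \emph{The $p$-rank stratification of Artin--Schreier curves}, Ann. Inst. Fourier 62 (2012), 707--726.
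\end{thebibliography}
\end{document}
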